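\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Optimal Low-Rank Approximation Rates for Elliptic Equations\\ with Rough Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many basis functions are needed to approximate the solutions of an elliptic equation with bounded measurable coefficients away from their sources. In dimension $d\geq 2$, we show that $O(\log^{d-1}(1/\epsilon))$ functions give accuracy $\epsilon$, just as for the Laplacian. The exponent obtained by Bebendorf and Hackbusch was $d+1$, which Ma later lowered to $d$. Our result gives the optimal ranks for the off-diagonal blocks of Green's operators and of inverse finite element matrices on arbitrary shape regular meshes, and the optimal local rate for multiscale spectral finite elements. For contrast $\kappa$ and wave number $k$ the bound is $O(k^d+(\sqrt{\kappa}\log(1/\epsilon))^{d-1})$. We prove that the second term is sharp in every dimension and that the first is sharp when $d\geq 3$. The exponent $d-1$ also holds in the uniform norm, including for equations in non-divergence form. The proofs repeat, across a chain of norms, the volume comparison which Siegel and Xu used to analyze the orthogonal greedy algorithm.
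\end{abstract}

\section{Introduction}
Let $\Omega\subset\mathbb{R}^d$, $d\geq 2$, be an open set and consider the equation
\begin{equation}\label{pde}
 -\nabla\cdot(A\nabla u)+qu=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega.
\end{equation}
Many fast algorithms rely on the fact that $u$ has few degrees of freedom away from the support of $f$. In terms of the Green's function, this means that there is an accurate expansion
\begin{equation}\label{separable}
 G(x,y)\approx\sum_{i=1}^n g_i(x)c_i(y)
\end{equation}
with few terms when $x$ and $y$ range over separated sets. Examples are the fast multipole method \cite{GR}, hierarchical matrices \cite{BH,Borm}, and generalized finite element methods for multiscale problems \cite{BL,Ma}. In each case the cost is governed by how fast $n$ grows with the accuracy.

Our subject is the size of $n$ when the coefficients have no regularity. We assume only that $A$ and $q$ are real and measurable on $\mathbb{R}^d$ and that
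\begin{equation}\label{ellipticity}
 |\xi|^2\leq A(x)\xi\cdot\xi,\qquad |A(x)\xi|^2\leq\kappa\,A(x)\xi\cdot\xi,\qquad |q(x)|\leq k^2
\end{equation}
for all $x,\xi\in\mathbb{R}^d$. For symmetric $A$ the first two conditions say that $I\leq A\leq\kappa I$, so $\kappa\geq 1$ is the contrast. The choice $q=-k^2$ gives the Helmholtz equation. We write
\begin{equation}
 a(u,v)=\int A\nabla u\cdot\nabla v+quv,\qquad \|u\|_U^2=\int_U A\nabla u\cdot\nabla u+k^2u^2
\end{equation}
for the bilinear form and for the energy seminorm on a set $U$.

We treat the continuous and discrete problems together. In the \emph{continuous case} we set $V=H_0^1(\Omega)$. In the \emph{discrete case} $\Omega$ is a bounded polyhedral domain and $V\subset H_0^1(\Omega)$ is the space of Lagrange finite elements of degree $p$ on a conforming simplicial mesh. The only assumption on the mesh is shape regularity, i.e.\ that $|T|\geq\nu h_T^d$ for every simplex $T$, where $h_T=\diam T$. Functions in $V$ are extended by zero to $\mathbb{R}^d$.

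Let $D\subset\mathbb{R}^d$ be a compact convex set with non-empty interior, which may meet $\partial\Omega$. Fix a separation distance $\rho>0$ and put
\begin{equation}
 D_r=\{x:\dist(x,D)\leq r\},\qquad R=\diam D+\rho.
\end{equation}
The space of local solutions and its unit ball are
\begin{equation}
 X=\{u\in V:~a(u,v)=0\text{ for all $v\in V$ supported in the interior of $D_\rho$}\},
\end{equation}
and $B=\{u\in X:\|u\|_{D_\rho}\leq 1\}$. The quantity which controls \eqref{separable} is the Kolmogorov width
\begin{equation}\label{width}
 d_n=\inf_{W\subset X,\ \dim W\leq n}\ \sup_{u\in B}\ \inf_{w\in W}\|u-w\|_D.
\end{equation}
It is also the local error of the optimal basis in the method of Babu\v{s}ka and Lipton \cite{BL}.

For the Laplacian on concentric balls, an expansion in spherical harmonics shows that $\log(1/d_n)$ is of order $n^{1/(d-1)}$. Accuracy $\epsilon$ thus requires about $\log^{d-1}(1/\epsilon)$ terms. For measurable coefficients there is no such expansion, since solutions may be no better than H\"older continuous. Bebendorf and Hackbusch \cite{BH} discovered that
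\begin{equation}\label{bh-bound}
 n\leq C\log^{d+1}(1/\epsilon)
\end{equation}
terms nevertheless suffice in \eqref{separable}, and essentially the same exponent was obtained for \eqref{width} in \cite{BL}. Discrete versions, which are the basis of the theory of hierarchical matrix inversion, were developed in \cite{Borm,FMP} and extended to graded meshes in \cite{AFM}. The best general bound known to us is due to Ma \cite{Ma}, who proved for a large class of equations that
\begin{equation}\label{ma-bound}
 d_n\leq C\exp(-cn^{1/d}),\qquad\text{i.e.}\qquad n\leq C\log^d(1/\epsilon).
\end{equation}
This leaves open whether rough coefficients really require more terms than constant ones. In the plane, the question is whether $d_n$ decays exponentially.

The gap comes from the method of proof. One divides $D_\rho\setminus D$ into $J\approx\log(1/\epsilon)$ layers and gains a constant factor in each, at the price of a new approximation space. A space which resolves the whole domain at scale $1/J$ has dimension about $J^d$, and one which resolves only the layer has dimension about $J^{d-1}$. Adding $J$ such spaces gives the counts \eqref{bh-bound} and \eqref{ma-bound}. To reach the exponent $d-1$, all of the layers together must cost no more than a single one.

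We close the gap by proving that
\begin{equation}\label{new-rate}
 d_n\leq 3\exp\left(-c\,\frac{\rho}{R}\,\frac{n^{1/(d-1)}}{\sqrt{\kappa}}\right)\qquad\text{for all }n\geq C(kR)^d.
\end{equation}
Here and below, unless we say otherwise, $C$ and $c$ are positive constants which depend only on $d$, and in the discrete case also on $p$ and $\nu$. In particular, they do not depend on $\Omega$, on the coefficients, or on the size and grading of the mesh. The rate is attained by a greedy selection of solutions. We also obtain the exponent $1/(d-1)$ in the uniform norm, where the argument covers equations in non-divergence form.

The idea of the proof comes from the analysis of the orthogonal greedy algorithm by Siegel and Xu \cite[Lemma 1]{SX}, which was put in product form and extended to Banach spaces by Li and Siegel \cite{LS}. They observed that $n$ vectors, each far from the span of its predecessors, generate a skewed simplex of large volume, and that such a simplex cannot fit in a set of small metric entropy. We make this comparison once in every layer, always for the same $n$ vectors. The volume ratios multiply while the dimension stays fixed.

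The argument has other precedents as well. Following a Gram determinant from one radius to the next is the method of Li \cite{Li} and of Li and Wang \cite{LW} for counting entire solutions of polynomial growth. The exponent $d-1$ appears in that problem too, see also Colding and Minicozzi \cite{CM}. In Hilbert spaces the multiplicativity of volumes is Horn's inequality \cite{Horn}. Our estimate on a single layer is a form of Widman's hole-filling argument \cite{Widman}.

Finally, we give matching lower bounds. Let $D$ be the unit ball and $\rho=1$, and let $N(\epsilon,\kappa,k)$ be the least $n$ such that $d_n\leq\epsilon$ in the continuous case for all $\Omega$ and all coefficients satisfying \eqref{ellipticity}. Our results show that for $\epsilon\leq\epsilon_0(d)$,
\begin{equation}\label{exact-order}
 N(\epsilon,\kappa,k)\eqsim k^d+\big(\sqrt{\kappa}\log(1/\epsilon)\big)^{d-1}.
\end{equation}
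This holds for all $d\geq 2$ and $\kappa\geq 1$ when $k\leq 1$, and for all $k$ when $d\geq 3$ and $\kappa\geq\kappa_0(d)$.

Section \ref{analysis-section} contains the volume lemma, the proof of \eqref{new-rate}, and its consequences for Green's operators and inverse matrices. Section \ref{uniform-section} treats the uniform norm. The lower bounds are proved in Section \ref{lower-section}, and we end with some remaining questions.

\section{Analysis of the Local Solution Spaces}\label{analysis-section}
Both of our upper bounds rest on the following lemma.

\begin{lemma}\label{volume-lemma}
Let $\|\cdot\|_0\geq\|\cdot\|_1\geq\cdots\geq\|\cdot\|_J$ be seminorms on a real vector space, with unit balls $B_0,\dots,B_J$, and let $0<\theta<1$. Given $g_1,\dots,g_n\in B_0$, let $\delta_i$ be the distance in $\|\cdot\|_J$ from $g_i$ to $\spn(g_1,\dots,g_{i-1})$.
\begin{enumerate}
\item[(a)] If for each $j\geq 1$ the ball $B_{j-1}$ can be covered by $2^n$ translates of $\frac{\theta}{4}B_j$, then
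\begin{equation}
 (\delta_1\cdots\delta_n)^{1/n}\leq n\theta^J.
\end{equation}
\item[(b)] If the seminorms come from semi-inner products, and for each $j\geq 1$ we have $\|u\|_j\leq\theta^2\|u\|_{j-1}$ on some subspace $Y_j$ of codimension at most $n/2$, then
\begin{equation}
 (\delta_1\cdots\delta_n)^{1/n}\leq\theta^J.
\end{equation}
\end{enumerate}
\end{lemma}
The subspaces $Y_j$ in (b) are unrelated to each other, and their intersection may have codimension $Jn/2$. We never form this intersection. It does not matter which directions contract at a given step, since the volume contracts in any case.

\begin{proof}
We may assume that every $\delta_i$ is positive. Then the $g_i$ are a basis of $E=\spn(g_1,\dots,g_n)$, and each $\|\cdot\|_j$ is a norm on $E$. We identify $E$ with $\mathbb{R}^n$ through this basis and let $v_j$ be the Lebesgue measure of $B_j\cap E$. We first show that in both cases
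\begin{equation}\label{one-step}
 v_{j-1}\leq\theta^nv_j.
\end{equation}
In case (a), the intersection of $E$ with a translate of $\frac{\theta}{4}B_j$ is either empty or contained in the translate of $\frac{\theta}{2}(B_j\cap E)$ by any one of its points. Hence $v_{j-1}\leq 2^n(\theta/2)^nv_j$.

In case (b), choose a basis of $E$ which is orthonormal for $\|\cdot\|_{j-1}$ and orthogonal for $\|\cdot\|_j$. Let $\mu_1,\dots,\mu_n\leq 1$ be the lengths of its elements in $\|\cdot\|_j$. Since $\dim(E\cap Y_j)\geq n/2$, the min-max principle shows that at least $n/2$ of the $\mu_i$ are at most $\theta^2$. Hence $v_{j-1}/v_j=\mu_1\cdots\mu_n\leq\theta^n$.

Multiplying the inequalities \eqref{one-step} gives
\begin{equation}\label{all-steps}
 v_0\leq\theta^{Jn}v_J.
\end{equation}
It remains to estimate the two ends. The set $B_0\cap E$ contains the convex hull of $\pm g_1,\dots,\pm g_n$, so $v_0\geq 2^n/n!$. If two points of $B_J\cap E$ agree in the coordinates $i+1,\dots,n$, then their $i$-th coordinates differ by at most $2/\delta_i$. By Fubini's theorem, $v_J\leq 2^n/(\delta_1\cdots\delta_n)$. Thus \eqref{all-steps} gives $\delta_1\cdots\delta_n\leq n!\,\theta^{Jn}$, which proves (a).

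In case (b), let $\omega_n$ be the volume of the Euclidean unit ball. Hadamard's inequality gives $v_0\geq\omega_n$, and Gram--Schmidt orthogonalization gives $v_J=\omega_n/(\delta_1\cdots\delta_n)$. Now (b) follows from \eqref{all-steps}.
\end{proof}

To turn the lemma into an approximation result we use the weak greedy algorithm from the theory of reduced bases \cite{BCDDPW}. Given a non-empty dictionary $\mathbb{D}\subset B$, start from $W_0=\{0\}$ and choose $g_i\in\mathbb{D}$ such that
\begin{equation}\label{greedy}
 \dist(g_i,W_{i-1})\geq\frac12\sup_{g\in\mathbb{D}}\dist(g,W_{i-1}),\qquad W_i=\spn(g_1,\dots,g_i).
\end{equation}
Distances are measured in $\|\cdot\|_D$. The supremum in \eqref{greedy} does not increase with $i$, so the error satisfies
\begin{equation}\label{greedy-error}
 e_n(\mathbb{D}):=\sup_{g\in\mathbb{D}}\dist(g,W_n)\leq 2\left(\prod_{i=1}^n\dist(g_i,W_{i-1})\right)^{1/n}.
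\end{equation}
We can now state our main result.

\begin{theorem}\label{main-theorem}
Suppose that \eqref{ellipticity} holds. In both the continuous and the discrete case, for every dictionary $\mathbb{D}\subset B$ and every integer $n\geq\max(1,C(kR)^d)$, we have
\begin{equation}\label{main-bound}
 e_n(\mathbb{D})\leq\epsilon_n:=3\exp\left(-c\,\frac{\rho}{R}\,\frac{n^{1/(d-1)}}{\sqrt{\kappa}}\right).
\end{equation}
In particular, taking $\mathbb{D}=B$ gives $d_n\leq\epsilon_n$.
\end{theorem}

The theorem does not require \eqref{pde} to be uniquely solvable, so it applies at resonant frequencies as well. Before proving it we give two consequences. For these we assume that $\Omega$ is bounded and $k=0$. The Green's operator $\mathcal{G}:L^2(\Omega)\to V$ is then defined by $a(\mathcal{G}f,v)=\int fv$ for all $v\in V$.

\begin{corollary}\label{green-corollary}
For each $n\geq 1$ there is a linear map $\mathcal{G}_n$ of rank at most $n+1$ such that
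\begin{equation}
 \|\mathcal{G}f-\mathcal{G}_nf\|_{L^2(D)}\leq\epsilon_n\diam(D)\diam(\Omega)\|f\|_{L^2(\Omega)}
\end{equation}
for all $f\in L^2(\Omega)$ which vanish on $D_\rho$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main-theorem} with $\mathbb{D}=B$. Since $\|\cdot\|_D$ comes from a semi-inner product, there is a linear map $P:X\to W_n$ which gives a best approximation. Let $\Pi u$ be the sum of $Pu$ and the mean of $u-Pu$ over $D$. The map $\Pi$ has rank at most $n+1$, and the Poincar\'e inequality on convex sets \cite{PW} gives
\begin{equation}\label{l2-bound}
 \|u-\Pi u\|_{L^2(D)}\leq\diam(D)\|u-Pu\|_D\leq\epsilon_n\diam(D)\|u\|_{\Omega},\qquad u\in X.
\end{equation}
If $f$ vanishes on $D_\rho$, then $u=\mathcal{G}f$ lies in $X$. By the Friedrichs inequality $\|u\|_{L^2}\leq\diam(\Omega)\|u\|_\Omega$, we have $\|u\|_\Omega^2=\int fu\leq\diam(\Omega)\|f\|_{L^2}\|u\|_\Omega$. So we may take $\mathcal{G}_nf=\Pi\mathcal{G}f$.
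\end{proof}

In the discrete case, let $\phi_i$ be the nodal basis function at the node $z_i$, scaled so that $\|\phi_i\|_{L^2}=1$, and let $\mathbf{A}_{ij}=a(\phi_j,\phi_i)$ be the stiffness matrix. The admissible blocks of a hierarchical matrix correspond to pairs of index sets for which $R/\rho$ is bounded.

\begin{corollary}\label{matrix-corollary}
Let $\tau$ and $\sigma$ be index sets such that $\phi_i$ is supported in $D$ for $i\in\tau$, and outside the interior of $D_\rho$ for $i\in\sigma$. For each $n\geq 1$ there is a matrix $\mathbf{M}$ of rank at most $n+1$ such that
\begin{equation}
 \|(\mathbf{A}^{-1})_{\tau\times\sigma}-\mathbf{M}\|_2\leq C\epsilon_n\diam(D)\diam(\Omega).
\end{equation}
\end{corollary}
\begin{proof}
For a continuous piecewise polynomial $w$ of degree $p$, put $\ell_i(w)=w(z_i)/\phi_i(z_i)$. Equivalence of norms on a reference simplex gives $\phi_i(z_i)^{-2}\leq C\sum_{T\ni z_i}|T|$ and $|T|\,w(z_i)^2\leq C\|w\|_{L^2(T)}^2$ for $z_i\in T$. Each simplex has a bounded number of nodes. Hence for every index set $\Lambda$,
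\begin{equation}\label{stability}
 \sum_{i\in\Lambda}\ell_i(w)^2\leq C\|w\|^2_{L^2(U_\Lambda)},
\end{equation}
where $U_\Lambda$ is the union of the supports of the $\phi_i$ with $i\in\Lambda$.

Let $b$ be a vector supported in $\sigma$, and put $x=\mathbf{A}^{-1}b$ and $u=\sum_ix_i\phi_i$. Then $a(u,v)=\sum_{i\in\sigma}b_i\ell_i(v)$ for $v\in V$. This vanishes when $v$ is supported in the interior of $D_\rho$, so $u\in X$. Taking $v=u$ and using \eqref{stability} and the Friedrichs inequality, we get $\|u\|_\Omega\leq C\diam(\Omega)|b|$. Define $\mathbf{M}b=(\ell_i(\Pi u))_{i\in\tau}$. Since $x_i=\ell_i(u)$, the result follows from \eqref{l2-bound} and from \eqref{stability} with $\Lambda=\tau$ and $w=u-\Pi u$.
\end{proof}

The proof of the theorem needs one more ingredient, which verifies the hypothesis of Lemma \ref{volume-lemma}(b) on a layer of width $w$.

\begin{lemma}\label{layer-lemma}
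There are constants $C_1$ and $c_1\in(0,1)$ with the following property. Let $r\geq 0$ and $w>0$ satisfy $r+w\leq\rho$ and $kw\leq 1$. Then $X$ has a subspace $Y$ of codimension at most $C_1\big((R/w)^{d-1}+(kR)^d\big)$ such that
\begin{equation}\label{layer-bound}
 \|u\|_{D_r}^2\leq\left(1-\frac{c_1}{\sqrt{\kappa}}\right)\|u\|_{D_{r+w}}^2,\qquad u\in Y.
\end{equation}
\end{lemma}
\begin{proof}
Put $t(x)=(\dist(x,D)-r)/w$, and consider the sets
\begin{equation}
\begin{gathered}
 U=\{t\leq 1\}=D_{r+w},\qquad U'=\{t\leq 0.7\},\qquad S=\{0<t\leq 1\},\\
 M=\{0.4\leq t\leq 0.6\},\qquad M'=\{0.3\leq t\leq 0.7\}.
\end{gathered}
\end{equation}
The set $U$ is convex and has diameter at most $2R$. Its inner parallel sets are convex as well, so they all have surface area at most $CR^{d-1}$. By the coarea formula,
\begin{equation}\label{collar}
 |\{x\in U:\dist(x,\partial U)\leq s\}|\leq CsR^{d-1},\qquad s>0.
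\end{equation}
In particular, $|S|\leq CwR^{d-1}$. We define $Y$ by three groups of linear conditions.

First, take a grid of cubes of diameter $w/10$ and require $u$ to have mean zero on each cube which meets $M'$. These cubes lie in $S$, so there are at most $C(R/w)^{d-1}$ of them. The Poincar\'e inequality on each cube gives
\begin{equation}\label{poincare-layer}
 \|u\|_{L^2(M')}\leq Cw\|\nabla u\|_{L^2(S)}\leq Cw\|u\|_S.
\end{equation}

Second, if $k>0$, take the grid of cubes of side $1/k$ and all of its dyadic refinements. Among the cubes contained in $U$, select the maximal ones which meet $U'$, and require $u$ to have mean zero on each of them. The selected cubes have disjoint interiors and cover $U'$. At most $C(kR)^d$ of them have side $1/k$. If a selected cube has side $s<1/k$, then its parent meets both $U'$ and the complement of $U$. Thus $2\sqrt{d}\,s\geq 0.3w$, and the cube lies within distance $2\sqrt{d}\,s$ of $\partial U$. By \eqref{collar} there are at most $C(R/s)^{d-1}$ such cubes. Since $d\geq 2$, the sum over the possible values of $s$ is at most $C(R/w)^{d-1}$. The Poincar\'e constant of a cube of side $s$ is $s/\pi$, so these conditions give
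\begin{equation}\label{poincare-bulk}
 k^2\|u\|_{L^2(U')}^2\leq\frac14\|u\|_U^2.
\end{equation}
For $k=0$ this holds without any conditions.

Third, in the discrete case, call a simplex $T$ large if $h_T>w/10$ and small otherwise. We require $u$ to vanish on every large simplex which meets $M$. Shrinking such a simplex toward a point of $T\cap M$ until its diameter is $w/10$ produces a subset of $T\cap S$ of measure at least $\nu(w/10)^d$. So there are at most $C(R/w)^{d-1}$ of these simplices, and each contributes $\binom{p+d}{d}$ conditions. This proves the bound on the codimension.

Now fix $u\in Y$. Let $\eta$ equal $1$ where $t\leq 0.4$, equal $0$ where $t\geq 0.6$, and be affine in $t$ in between. It has Lipschitz constant at most $5/w$. In the continuous case, set $v=\eta u$ and $\Sigma=M$. In the discrete case, let $v$ be the nodal interpolant of $\eta u$, and let $\Sigma$ be the union of the small simplices which meet $M$. In both cases $v\in V$ and $\Sigma\subset M'$. With $Z=\{t\leq 0.4\}\setminus\Sigma$, we have
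\begin{equation}\label{test-function}
 D_r\subset Z,\qquad v=u\ \text{ on }Z,\qquad v=0\ \text{ outside }Z\cup\Sigma.
\end{equation}
To see this in the discrete case, note that $u=v=0$ on the large simplices which meet $M$, and that a simplex which misses $M$ lies entirely in $\{t<0.4\}$ or entirely in $\{t>0.6\}$.

We also have
\begin{equation}\label{cutoff-bound}
 \|v\|_{L^2(\Sigma)}\leq C\|u\|_{L^2(\Sigma)},\qquad \|\nabla v\|_{L^2(\Sigma)}\leq\|\nabla u\|_{L^2(\Sigma)}+\frac{C}{w}\|u\|_{L^2(\Sigma)}.
\end{equation}
In the continuous case this is the product rule. In the discrete case, let $T$ be a small simplex and $\eta_T$ a value of $\eta$ on $T$. The polynomial $v-\eta_Tu$ has nodal values bounded by $5(h_T/w)\|u\|_{L^\infty(T)}$. By equivalence of norms,
\[
 \|v-\eta_Tu\|_{L^2(T)}\leq C(h_T/w)\|u\|_{L^2(T)}.
\]
The inverse inequality then gives $\|\nabla v-\eta_T\nabla u\|_{L^2(T)}\leq Cw^{-1}\|u\|_{L^2(T)}$, and \eqref{cutoff-bound} follows by summing over $T$. Combining \eqref{cutoff-bound} with \eqref{poincare-layer} and $kw\leq 1$, we obtain
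\begin{equation}\label{test-energy}
 \|\nabla v\|_{L^2(\Sigma)}+k\|v\|_{L^2(\Sigma)}\leq C\|u\|_S.
\end{equation}

The function $v$ is supported in $U'$, so $a(u,v)=0$. By \eqref{ellipticity} we have $\|A\nabla u\|_{L^2(\Sigma)}\leq\sqrt{\kappa}\|u\|_S$. Hence \eqref{test-function} and \eqref{test-energy} give
\begin{equation}
 \int_Z\big(A\nabla u\cdot\nabla u+qu^2\big)=-\int_\Sigma\big(A\nabla u\cdot\nabla v+quv\big)\leq C\sqrt{\kappa}\|u\|_S^2.
\end{equation}
Since $D_r\subset Z\subset U'$ and $k^2-q\leq 2k^2$, it follows from \eqref{poincare-bulk} that
\begin{equation}
 \|u\|_{D_r}^2\leq C\sqrt{\kappa}\|u\|_S^2+\frac12\|u\|_U^2.
\end{equation}
Adding $\|u\|_S^2$ to both sides turns the left side into $\|u\|_U^2$. Thus $\|u\|_U^2\leq 2(1+C\sqrt{\kappa})\|u\|_S^2$, which gives \eqref{layer-bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-theorem}]
Let $n\geq\max(1,2^{d+1}C_1(kR)^d)$, and put
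\begin{equation}
 m=\left(\frac{n}{4C_1}\right)^{1/(d-1)},\qquad J=\left\lfloor\frac{\rho m}{R}\right\rfloor,\qquad \theta=\left(1-\frac{c_1}{\sqrt{\kappa}}\right)^{1/4}.
\end{equation}
We claim that $e_n(\mathbb{D})\leq 2\theta^J$. This is clear if $J=0$, because $e_n(\mathbb{D})\leq 1$.

Otherwise, let $w=\rho/J$, so that $\max(1,m/2)\leq R/w\leq m$. Our assumption on $n$ gives $m/2\geq(kR)^{d/(d-1)}$. Hence $R/w\geq kR$, i.e.\ $kw\leq 1$. Moreover,
\begin{equation}
 C_1\big((R/w)^{d-1}+(kR)^d\big)\leq\frac n4+\frac n4=\frac n2.
\end{equation}
By Lemma \ref{layer-lemma}, the seminorms $\|u\|_j=\|u\|_{D_{\rho-jw}}$, $j=0,\dots,J$, satisfy the hypothesis of Lemma \ref{volume-lemma}(b) on $X$. Applying that lemma to the elements chosen in \eqref{greedy} and using \eqref{greedy-error} proves the claim. Since $J\geq\rho m/R-1$, we conclude that
\begin{equation}
 e_n(\mathbb{D})\leq 2\exp\left(-\frac{c_1J}{4\sqrt{\kappa}}\right)\leq 2e^{1/4}\exp\left(-\frac{c_1\rho m}{4R\sqrt{\kappa}}\right),
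\end{equation}
which gives \eqref{main-bound}.
\end{proof}

\section{Approximation in the Uniform Norm}\label{uniform-section}
We now turn to pointwise estimates, for which we use the entropy form of Lemma \ref{volume-lemma}. No energy is needed here, so we can consider either of the equations
\begin{equation}\label{two-equations}
 \nabla\cdot(A\nabla u)=0\qquad\text{or}\qquad\sum_{i,j=1}^dA_{ij}\partial_i\partial_ju=0
\end{equation}
in the interior $U$ of $D_\rho$, with $A$ measurable and satisfying \eqref{ellipticity}. Fix one of them and let $X_\infty$ be its space of bounded continuous solutions. These are weak solutions in $H^1_{\rm loc}(U)$ for the first equation, and strong solutions in $W^{2,d}_{\rm loc}(U)$ for the second.

We use two classical properties of $u\in X_\infty$. The first is the maximum principle \cite[Theorems 8.1 and 9.1]{GT},
\begin{equation}\label{maximum-principle}
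 \sup_{D_r}|u|=\sup_{\partial D_r}|u|,\qquad 0\leq r<\rho.
\end{equation}
The second is the interior H\"older estimate, due to De Giorgi and Nash for the first equation and to Krylov and Safonov for the second \cite[Theorem 8.22 and Corollary 9.24]{GT}. It provides $C_0,\alpha>0$, depending only on $d$ and $\kappa$, such that for every open ball $B(x,w)\subset U$,
\begin{equation}\label{holder}
 |u(y)-u(x)|\leq C_0\left(\frac{|y-x|}{w}\right)^\alpha\sup_{B(x,w)}|u|,\qquad |y-x|\leq w/2.
\end{equation}

\begin{theorem}\label{uniform-theorem}
Let $\mathbb{D}\subset\{u\in X_\infty:\sup_U|u|\leq 1\}$, and run the algorithm \eqref{greedy} with distances measured in the uniform norm on $D$. Then for all $n\geq 1$,
\begin{equation}
 e_n(\mathbb{D})\leq 4n\exp\left(-c\,\frac{\rho}{R}\,n^{1/(d-1)}\right),
\end{equation}
where $c>0$ depends only on $d$ and $\kappa$.
\end{theorem}
For example, let $G$ be the Green's function of the first equation in a bounded domain $\Omega\supset D_\rho$. Take $\mathbb{D}$ to consist of the normalized functions $G(\cdot,y)$ with $y\in\Omega\setminus D_\rho$. For bounded $R/\rho$, the theorem provides $n=O(\log^{d-1}(1/\epsilon))$ source points $y_i$ and coefficients $c_i(y)$ such that
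\begin{equation}
 \sup_{x\in D}\left|G(x,y)-\sum_{i=1}^nG(x,y_i)c_i(y)\right|\leq\epsilon\sup_{x\in D_\rho}|G(x,y)|,\qquad y\in\Omega\setminus D_\rho.
\end{equation}

\begin{proof}
In this proof constants may depend on $\kappa$. Let $J\geq 1$ and $w=\rho/J$. Put $\|u\|_0=\sup_U|u|$ and $\|u\|_j=\sup_{D_{\rho-jw}}|u|$ for $j=1,\dots,J$, and let $B_j\subset X_\infty$ be the corresponding unit balls. Choose $s\in(0,1/2]$ with $C_0s^\alpha\leq 1/32$.

Fix $j\geq 1$. The surface $\Gamma=\partial D_{\rho-jw}$ is the image of an enclosing sphere of radius $2R$ under the nearest point projection onto $D_{\rho-jw}$, which is $1$-Lipschitz. So there are points $x_1,\dots,x_m\in\Gamma$, with $m\leq C(R/w)^{d-1}$, such that every point of $\Gamma$ is within distance $sw$ of one of them.

Divide $[-1,1]$ into $32$ intervals of length $1/16$, and sort the functions $u\in B_{j-1}$ into at most $2^{5m}$ classes according to the intervals containing $u(x_1),\dots,u(x_m)$. Each ball $B(x_i,w)$ lies in the interior of $D_{\rho-(j-1)w}$. By \eqref{holder}, two functions in the same class therefore differ on $\Gamma$ by at most $\frac1{16}+\frac2{32}=\frac18$. Their difference is a solution, so by \eqref{maximum-principle} it lies in $\frac18B_j$.

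Thus there is a constant $C_2$ such that the hypothesis of Lemma \ref{volume-lemma}(a) holds with $\theta=1/2$ whenever $n\geq C_2(RJ/\rho)^{d-1}$. By \eqref{greedy-error} we then have $e_n(\mathbb{D})\leq 2n2^{-J}$, and this bound is trivially true for $J=0$. The choice $J=\lfloor(\rho/R)(n/C_2)^{1/(d-1)}\rfloor$ completes the proof.
\end{proof}

\section{Lower Bounds}\label{lower-section}
Here we show that Theorem \ref{main-theorem} has the correct dependence on $n$, on $\kappa$, and, for $d\geq 3$, on $k$. Throughout, we are in the continuous case, $D$ is the closed unit ball, $\rho=1$, and $\Omega=(-4,4)^d$. We use the following standard observation. If $F\subset X$ is a subspace with $\dim F>n$ on which $\|\cdot\|_{D_\rho}$ is a norm, then
\begin{equation}\label{bernstein}
 d_n\geq\inf_{0\neq u\in F}\frac{\|u\|_D}{\|u\|_{D_\rho}}.
\end{equation}
Indeed, for any $W$ of dimension at most $n$, some non-zero $u\in F$ is orthogonal to $W$ with respect to $\|\cdot\|_D$.

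\begin{proposition}\label{contrast-proposition}
For each $\kappa\geq 1$ there is a symmetric $A$ with $I\leq A\leq\kappa I$ such that, with $q=0$ and any $k\geq 0$,
\begin{equation}
 d_n\geq 2^{-d/2}\exp\left(-C\,\frac{n^{1/(d-1)}}{\sqrt{\kappa}}\right),\qquad n\geq 1.
\end{equation}
\end{proposition}
Thus neither the power of $n$ nor the power of $\kappa$ in \eqref{main-bound} can be improved. The coefficient is the radial one familiar from Meyers' example \cite{Meyers}, and for $\kappa=1$ the computation is the classical one for the Laplacian.

\begin{proof}
Let $A(x)=I+(\kappa-1)xx^T/|x|^2$ for $x\neq 0$. In polar coordinates the equation reads
\begin{equation}
 \kappa r^{1-d}\partial_r(r^{d-1}\partial_ru)+r^{-2}\Delta_{S^{d-1}}u=0.
\end{equation}
If $Y$ is a spherical harmonic of degree $j\geq 1$, then $u_Y=r^{\gamma_j}Y$ solves it away from the origin, where $\gamma_j>0$ is determined by
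\begin{equation}
 \kappa\gamma_j(\gamma_j+d-2)=j(j+d-2).
\end{equation}
Note that $\gamma_j\leq j\sqrt{d/\kappa}$. The function $u_Y$ lies in $H^1_{\rm loc}(\mathbb{R}^d)$, and the integral of $|A\nabla u_Y|$ over the sphere of radius $r$ is $O(r^{\gamma_j+d-2})$, which tends to zero with $r$. So $u_Y$ is a weak solution across the origin. If $\chi$ is a smooth radial function with $\chi=1$ for $r\leq 2$ and $\chi=0$ for $r\geq 3$, then $\chi u_Y\in X$.

Let $Y$ run through an orthonormal basis of spherical harmonics of degrees $1,\dots,l$, and let $F$ be the span of the functions $\chi u_Y$. Since $\dim F\geq cl^{d-1}$, we can choose $l\leq Cn^{1/(d-1)}$ such that $\dim F>n$. These functions are orthogonal for both $\|\cdot\|_D$ and $\|\cdot\|_{D_\rho}$. By homogeneity, passing from the ball of radius $1$ to the ball of radius $2$ multiplies the two terms in the energy of $u_Y$ by $2^{2\gamma_j+d-2}$ and $2^{2\gamma_j+d}$, respectively. Hence $\|u\|_D\geq 2^{-\gamma_l-d/2}\|u\|_{D_\rho}$ on $F$, and \eqref{bernstein} gives the result.
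\end{proof}

The same functions show that the exponent $1/(d-1)$ in Corollary \ref{green-corollary} is optimal. For $\kappa=1$, the sources $f_Y=-\Delta(\chi r^jY)$ vanish on $D_\rho$, are mutually orthogonal, and have $L^2$ norm at most $C(1+j)3^j$. The solutions $\mathcal{G}f_Y=\chi r^jY$ are orthogonal in $L^2(D)$ and have norm $(2j+d)^{-1/2}$ there. So every approximation of rank $n$ has error at least $c4^{-l}\geq c\exp(-Cn^{1/(d-1)})$.

\begin{proposition}\label{frequency-proposition}
Let $d\geq 3$. There is a $\kappa_0=\kappa_0(d)$ such that for every $k>0$ there is a symmetric $A$ with $I\leq A\leq\kappa_0I$ for which, with $q=-k^2$,
\begin{equation}
 d_n=1\qquad\text{for all }n<\lfloor ck\rfloor^d.
\end{equation}
\end{proposition}
Some growth of the rank with $k$ is unavoidable even for constant coefficients \cite{EZ}. The proposition shows that for rough coefficients there may be no decay at all before the threshold in Theorem \ref{main-theorem}.

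\begin{proof}
Filonov \cite{Filonov} constructed, for $d\geq 3$, a symmetric, bounded and uniformly positive definite matrix function $A_0$, a number $\lambda>0$, and a non-zero $u_0\in C_c^\infty(\mathbb{R}^d)$ such that $-\nabla\cdot(A_0\nabla u_0)=\lambda u_0$. Multiplying the equation by a constant, we may assume that $I\leq A_0\leq\kappa_0I$.

The function $u_0(kx/\sqrt{\lambda})$ solves the same equation with coefficient $A_0(kx/\sqrt{\lambda})$ and eigenvalue $k^2$. It is supported in an open cube of side $C/k$. Place $\lfloor ck\rfloor^d$ disjoint translates of this cube in $D$. Let $A$ be the correspondingly translated coefficient on each of them, and let $A=I$ elsewhere. The translated solutions lie in $X$, have disjoint supports, and vanish outside $D$. Hence $\|u\|_D=\|u\|_{D_\rho}$ on their span, and the result follows from \eqref{bernstein}.
\end{proof}

Theorem \ref{main-theorem} gives the upper bound in \eqref{exact-order}. Proposition \ref{contrast-proposition} bounds $N(\epsilon,\kappa,k)$ from below by a multiple of the second term, which dominates the first when $k$ is bounded. For large $k$, Proposition \ref{frequency-proposition} bounds it from below by a multiple of the first term. This proves \eqref{exact-order}.

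\section{Conclusion}
Rough coefficients do not change the order of the rank needed to approximate an elliptic solution operator away from the diagonal. This order is $\log^{d-1}(1/\epsilon)$, both for the equation and, uniformly in the mesh, as an upper bound for its finite element discretizations. Several questions remain. The example which shows that the factor $\sqrt{\kappa}$ is necessary is anisotropic, and we have not determined the best dependence on the contrast for scalar coefficients. We also do not know whether the term $k^2$ is necessary in the plane, where unique continuation rules out the construction in Proposition \ref{frequency-proposition}. Finally, Lemma \ref{volume-lemma} asks only for an estimate on a single layer, and it would be useful to establish such estimates near Neumann boundaries and for Maxwell's equations.

\begin{thebibliography}{99}
\bibitem{AFM} N. Angleitner, M. Faustmann, J. M. Melenk, Approximating inverse FEM matrices on non-uniform meshes with $\mathcal{H}$-matrices, Calcolo 58 (2021).
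\bibitem{BL} I. Babu\v{s}ka, R. Lipton, Optimal local approximation spaces for generalized finite element methods with application to multiscale problems, Multiscale Model. Simul. 9 (2011).
\bibitem{BH} M. Bebendorf, W. Hackbusch, Existence of $\mathcal{H}$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients, Numer. Math. 95 (2003).
\bibitem{BCDDPW} P. Binev, A. Cohen, W. Dahmen, R. DeVore, G. Petrova, P. Wojtaszczyk, Convergence rates for greedy algorithms in reduced basis methods, SIAM J. Math. Anal. 43 (2011).
\bibitem{Borm} S. B\"orm, Approximation of solution operators of elliptic partial differential equations by $\mathcal{H}$- and $\mathcal{H}^2$-matrices, Numer. Math. 115 (2010).
\bibitem{CM} T. H. Colding, W. P. Minicozzi II, Weyl type bounds for harmonic functions, Invent. Math. 131 (1998).
\bibitem{EZ} B. Engquist, H. Zhao, Approximate separability of the Green's function of the Helmholtz equation in the high frequency limit, Comm. Pure Appl. Math. 71 (2018).
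\bibitem{Filonov} N. Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, J. Math. Sci. 106 (2001).
\bibitem{FMP} M. Faustmann, J. M. Melenk, D. Praetorius, $\mathcal{H}$-matrix approximability of the inverses of FEM matrices, Numer. Math. 131 (2015).
\bibitem{GT} D. Gilbarg, N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.
\bibitem{GR} L. Greengard, V. Rokhlin, A fast algorithm for particle simulations, J. Comput. Phys. 73 (1987).
\bibitem{Horn} A. Horn, On the singular values of a product of completely continuous operators, Proc. Nat. Acad. Sci. USA 36 (1950).
\bibitem{Li} P. Li, Harmonic sections of polynomial growth, Math. Res. Lett. 4 (1997).
\bibitem{LW} P. Li, J. Wang, Counting dimensions of $L$-harmonic functions, Ann. of Math. 152 (2000).
\bibitem{LS} Y. Li, J. W. Siegel, Entropy-based convergence rates of greedy algorithms, Math. Models Methods Appl. Sci. 34 (2024).
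\bibitem{Ma} C. Ma, A unified framework for multiscale spectral generalized FEMs and low-rank approximations to multiscale PDEs, Found. Comput. Math. (2025).
\bibitem{Meyers} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, Ann. Scuola Norm. Sup. Pisa 17 (1963).
\bibitem{PW} L. E. Payne, H. F. Weinberger, An optimal Poincar\'e inequality for convex domains, Arch. Rational Mech. Anal. 5 (1960). See also M. Bebendorf, A note on the Poincar\'e inequality for convex domains, Z. Anal. Anwend. 22 (2003).
\bibitem{SX} J. W. Siegel, J. Xu, Optimal convergence rates for the orthogonal greedy algorithm, IEEE Trans. Inform. Theory 68 (2022), arXiv:2106.15000.
\bibitem{Widman} K.-O. Widman, H\"older continuity of solutions of elliptic systems, Manuscripta Math. 5 (1971).
\end{thebibliography}

\end{document}
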